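\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[T1]{fontenc}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{rk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}

\title{\textbf{Scalar behavior at all but countably many blow-up points\\ for gradient systems of semilinear wave equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the blow-up points of the system $\partial_t^2u=\partial_x^2u+\nabla F(u)$, where $F$ is any superquadratic homogeneous potential on $\R^m$ which is analytic away from the origin. No sign, symmetry or nondegeneracy condition is imposed. Outside a countable set, the blow-up curve is differentiable and spacelike, and the solution converges to a scalar soliton. The other points are either spacelike corners, which carry one non-scalar soliton, or characteristic points, which carry several solitons. At every point, the blow-up rate exceeds the ODE rate by at most a power of the logarithm, with a sharp exponent. Characteristic points are isolated under an explicit condition on the critical values of $F$ on the sphere. The constant in this condition is optimal: unlike in the real and complex pure power cases, characteristic points accumulate for some cubic systems.
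\end{abstract}

{\bf MSC 2020 Classification}: 35B40, 35B44, 35L05, 35L52, 35L67, 35L71

\medskip

{\bf Keywords}: Systems of semilinear wave equations, blow-up curve, characteristic points, multi-solitons, blow-up rate

\section{Introduction}

We study blow-up for the system
\begin{equation}\label{equ}
\partial_t^2u=\partial_x^2u+f(u),\qquad f=\nabla F,\qquad u(x,t)\in\R^m,\quad x\in\R,
\end{equation}
with data in the uniformly local energy space $H^1_{loc,u}\times L^2_{loc,u}$. The only assumption is that, for some $p>1$,
\begin{equation}\label{hyp}
F\mbox{ is real-analytic on }\R^m\setminus\{0\}\quad\mbox{and}\quad F(\lambda z)=\lambda^{p+1}F(z)\mbox{ for }\lambda\ge0 .
\end{equation}
This includes the pure power $f(u)=|u|^{p-1}u$, and every homogeneous polynomial $F$ of degree at least $3$, whatever its sign. We put $a=\frac2{p-1}$.

A solution which is not global has a maximal domain $D=\{0\le t<T(x)\}$, where $T$ is $1$-Lipschitz (see Alinhac \cite{Al}). We call $x_0$ non-characteristic if $T(x)\ge T(x_0)-\delta_0|x-x_0|$ near $x_0$ for some $\delta_0<1$, and characteristic otherwise. These two sets of points are denoted by $\cR$ and $\cS$.

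\bigskip

The results are stated in similarity variables based on the proper time. Take $t_0>0$ such that $u$ is bounded in the energy space on $[0,2t_0]$. Let $0\le\chi(t)\le1$ be smooth, equal to $0$ for $t\le t_0/2$ and to $1$ for $t\ge t_0$. With $T_0=T(x_0)$, set
\begin{equation}\label{defv}
v_{x_0}(\xi,s)=e^{-as}(\chi u)\big(x_0+e^{-s}\sinh\xi,\;T_0-e^{-s}\cosh\xi\big),\qquad(\xi,s)\in\R^2 .
\end{equation}
The cut-off only serves to define $v_{x_0}$ for all $\xi$. For $t\ge t_0$, the usual unknown $w=(T_0-t)^au$ equals $v_{x_0}\cosh^a\xi$, and the usual space variable is $y=\tanh\xi$. We write $\cH=H^1(\R)\times L^2(\R)$, $\|\cdot\|$ for the $L^2$ norm, and
\[
\|w\|_1^2=\|w'\|^2+a^2\|w\|^2,\qquad \cE(w)=\frac12\|w\|_1^2-\int_\R F(w)\,d\xi .
\]
A \emph{soliton} is a nonzero solution $Q\in H^1(\R,\R^m)$ of
\begin{equation}\label{eqQ}
Q''-a^2Q+f(Q)=0 .
\end{equation}
It is called \emph{scalar} if
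\begin{equation}\label{scalar}
Q(\xi)=\kappa\cosh^{-a}(\xi-\zeta),\quad\mbox{where }\zeta\in\R,\ \kappa\in\R^m\setminus\{0\},\ f(\kappa)=a(a+1)\kappa .
\end{equation}
Scalar solitons correspond to Lorentz transforms of space-independent solutions. We denote by $E_*>0$ the infimum of $\cE$ over all solitons, and by $\bar E(x_0)$ the limit of $\cE(v_{x_0}(s))$ as $s\to\infty$, which will be shown to exist.

\bigskip

For the real-valued pure power, the theory is complete. After the work of Caffarelli and Friedman \cite{CF}, it was built by Merle and Zaag \cite{MZ03,MZ07,MZ08,MZ12a,MZ12b} and C\^ote and Zaag \cite{CZ}; see the survey \cite{Z}. The set $\cR$ is open, $T$ is $C^1$ on $\cR$, and each point of $\cR$ carries one soliton. Points of $\cS$ are isolated, and carry $k\ge2$ solitons driven by a first order Toda system. The complex-valued pure power was treated by Azaiez \cite{A} on $\cR$, and by Azaiez, Jendrej and Zaag \cite{AJZ} on $\cS$. See Azaiez and Zaag \cite{AZ} for the vector-valued pure power on $\cR$, and Hamza and Zaag \cite{HZ} for energy bounds on $\cS$ for a scalar equation without scaling invariance.

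The motivation given in \cite{AJZ} is that physical models are usually systems. However, the classifications above rest on an explicit list of the solitons and on the spectrum of the linearized operator. Neither is available under \eqref{hyp}: solitons are then homoclinic orbits of a Hamiltonian system with $m$ degrees of freedom, and they may be non-scalar, degenerate or highly unstable. Our main result shows that a classification still holds.

\begin{mainthm}[Classification of blow-up points]\label{th1}
Let $u$ be a blow-up solution of \eqref{equ}. Every $x_0\in\R$ is of exactly one of the following kinds.

\smallskip\noindent
(i) {\bf Scalar point}: $(v_{x_0},\partial_sv_{x_0})(s)\to(Q,0)$ in $\cH$, with $Q$ as in \eqref{scalar}. Then $x_0\in\cR$, $T$ is differentiable at $x_0$, and $T'(x_0)=-\tanh\zeta$.

\smallskip\noindent
(ii) {\bf Spacelike corner}: $(v_{x_0},\partial_sv_{x_0})(s)\to(Q,0)$ in $\cH$, where $Q$ is a non-scalar soliton. Then $x_0\in\cR$, and $T$ has one-sided derivatives with $-1<T'_r(x_0)<T'_l(x_0)<1$.

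\smallskip\noindent
(iii) {\bf Characteristic point}: every sequence $s_n\to\infty$ has a subsequence along which
\begin{equation}\label{decomp}
\Big\|v_{x_0}(s_n)-\sum_{j=1}^kQ_j(\cdot-\zeta_{j,n})\Big\|_1+\|\partial_sv_{x_0}(s_n)\|\to0,\qquad\zeta_{j+1,n}-\zeta_{j,n}\to\infty,
\end{equation}
with $k\ge2$ solitons $Q_j$ such that $\sum_j\cE(Q_j)=\bar E(x_0)$. Then $x_0\in\cS$, and on both sides
\[
\liminf_{x\to x_0^\pm}\frac{T(x)-T(x_0)}{|x-x_0|}=-1 .
\]
Moreover, all points outside a countable set are scalar.
\end{mainthm}

\begin{rk}
The gradient structure cannot be dropped. The complex-valued equation $\partial_t^2u=\partial_x^2u+u^3$ has the solution $2/(1-t+ix)$, for which $T(x)=1+|x|$ and $\cS=\R\setminus\{0\}$.
\end{rk}

\begin{rk}
Case (ii) is absent for the pure power, but it does occur. By Lemma \ref{lemQ} and the finite speed of propagation, every soliton is the profile of some solution. In case (iii), we obtain less than \cite{CZ,AJZ} do for their equations. We do not prove that $k$ and the $Q_j$ are independent of the subsequence, nor that the lower limits are limits.
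\end{rk}

Next, we bound the blow-up rate at every point.

\begin{mainthm}[Blow-up rate]\label{th2}
Let $x_0\in\R$, $T_0=T(x_0)$ and $\nu>\frac12\big(\frac{\bar E(x_0)}{E_*}-1\big)$. For $t<T_0$ close to $T_0$ and $x$ close to $x_0$,
\[
\sup_{|y-x_0|<T_0-t}|u(y,t)|\le\frac{C|\log(T_0-t)|^{\nu}}{(T_0-t)^{\frac2{p-1}}},\qquad
T(x)\ge T_0-|x-x_0|+\frac{|x-x_0|}{C\,|\log|x-x_0||^{(p-1)\nu}} .
\]
If $x_0\in\cR$, these bounds hold with $\nu=0$.
\end{mainthm}

\begin{rk}
The threshold for $\nu$ is sharp. For the real pure power, $\bar E(x_0)=kE_*$, the true exponent is $\frac{k-1}2$ by \cite{MZ12b}, and every $k\ge2$ occurs by \cite{CZ}. In this sense, the scalar equation is the worst gradient system.
\end{rk}

Finally, we describe the set $\cS$. Here general systems behave differently from the pure power.

\begin{mainthm}[Structure of the set of characteristic points]\label{th3}
$ $\\
(i) In any bounded interval, $\cS$ is a finite union of discrete sets. In particular, it is countable and nowhere dense.\\
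(ii) If every scalar soliton has energy less than $2E_*$, then $\cS$ is locally finite.\\
(iii) For every small $\gamma>0$, the system with
\begin{equation}\label{Fex}
F(z_1,z_2)=\frac14(z_1^4+z_2^4)-\frac\gamma2z_1^2z_2^2
\end{equation}
has a smooth solution whose characteristic points accumulate at a non-characteristic point.
\end{mainthm}

\begin{rk}
Scalar solitons correspond to the critical points $\omega$ of $F$ on the unit sphere with $F(\omega)>0$, and their energy is $c_pF(\omega)^{-a}$. The sharp Sobolev inequality, applied to $|Q|$, shows that $E_*$ is attained when $\omega$ is a maximum point. Hence the condition in (ii) means that all positive critical values exceed $2^{-\frac{p-1}2}\max_{|\omega|=1}F$. For \eqref{Fex}, the scalar solitons have energy $E_*$ or $2E_*/(1-\gamma)$, so the constant $2$ in (ii) cannot be increased.
\end{rk}

Several ingredients of the proofs are known:\\
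- the Lyapunov functional of Antonini and Merle \cite{AM}, the concavity argument of Levine \cite{L}, and the way Merle and Zaag \cite{MZ03,MZ07} derive bounds from energy identities;\\
- the fact, discovered in \cite{MZ12b}, that points near a characteristic point lose all solitons but one;\\
- concentration-compactness for damped Klein-Gordon equations (Feireisl \cite{F}; see also C\^ote, Martel and Yuan \cite{CMY}), and the convergence method of Simon \cite{S} (see also \cite{HJ,Ch}).

\medskip

Two further arguments replace the spectral theory and the Toda system. First, for every self-similar solution, the function $|u|^{-1/a}$ is concave along null lines. This determines the shape of the blow-up curve, and gives an energy drop at nearby points, without any list of solitons. Second, the twice integrated energy density obeys a comparison principle. It comes from a local energy identity of the kind used for parabolic systems by Bethuel, Orlandi and Smets \cite{BOS}, and plays the role of the comparison principle for the Toda system in \cite{CZ}.

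\bigskip

The paper is organized as follows:\\
- In Section \ref{sec2}, we bound the solution and decompose it into solitons.\\
- In Section \ref{sec3}, we show that the outermost solitons determine the blow-up curve.\\
- In Section \ref{sec4}, we control the motion of the solitons.\\
- In Section \ref{sec5}, we deduce Theorems \ref{th1} and \ref{th2}, and items (i) and (ii) of Theorem \ref{th3}.\\
- In Section \ref{sec6}, we construct the example of item (iii).

\section{Decomposition into solitons at an arbitrary blow-up point}\label{sec2}

There are two steps:\\
- In Section \ref{sec21}, we prove energy bounds which are uniform with respect to the vertex.\\
- In Section \ref{sec22}, we obtain \eqref{decomp} with $k\ge1$.

\medskip

By \eqref{hyp}, $f$ is $C^1$, $|f'(z)|\le C|z|^{p-1}$ and $z\cdot f(z)=(p+1)F(z)$. We fix a small $\eta>0$, depending only on $p$, and $\eps_0>0$ such that
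\begin{equation}\label{eta}
|f'(z)|\le\eta\quad\mbox{for }|z|\le\eps_0 .
\end{equation}
Given a vertex $(x_0,T_0)$, we use the null coordinates
\[
\alpha=T_0-t+(x-x_0)=e^{\xi-s},\qquad\beta=T_0-t-(x-x_0)=e^{-\xi-s},
\]
the last expressions being valid in the backward light cone $\{\alpha,\beta>0\}$. The equation reads $4\partial_\alpha\partial_\beta u=f(u)$. Thus, on any rectangle contained in $D$,
\begin{equation}\label{rect}
u(\alpha,\beta)=u(\alpha,\beta_1)+u(\alpha_1,\beta)-u(\alpha_1,\beta_1)+\frac14\int_\alpha^{\alpha_1}\!\!\int_\beta^{\beta_1}f(u).
\end{equation}
We also use the \emph{continuation criterion}: if $u$ is defined and bounded in the open backward light cone of a point, then this point lies in $D$. Indeed, a globally Lipschitz truncation of $f$ gives a global continuous solution. It coincides with $u$ in the cone, and solves \eqref{equ} near its closure.

\subsection{Energy bounds}\label{sec21}

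In this subsection, $v$ is defined by \eqref{defv} for any vertex with $2t_0\le T_0\le\min(T(x_0),\bar T)$, where $\bar T$ is fixed. Constants depend only on $F$, $\chi$, $\bar T$ and the bound for $u$ on $[0,2t_0]$. We have
\begin{equation}\label{eqv}
v_{ss}+2av_s+a^2v-v_{\xi\xi}=f(v)+h,\qquad h=e^{-(a+2)s}\big(\chi''u+2\chi'\partial_tu+(\chi-\chi^p)f(u)\big).
\end{equation}
Both $v$ and $h$ vanish for $|\xi|\ge s+C$, and in particular for $s\le-C$. Moreover,
\begin{equation}\label{h}
\|h(s)\|\le Ce^{-(a+1)s}.
\end{equation}
Indeed, the support of $h(s)$ has bounded measure, and $\alpha,\beta\ge ce^{-2s}$ on it. There, by d'Alembert's formula, $\partial_tu$ is the sum of a bounded function, an $L^2$ function of $\alpha$ and an $L^2$ function of $\beta$. Since $d\xi=d\alpha/\alpha=-d\beta/\beta$, \eqref{h} follows.

The pair $(v,v_s)(s)\in\cH$ only involves $u$ on a compact spacelike arc of $D$. It therefore depends continuously on $s$, on the vertex and on the initial data.

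Let $E(s)=\frac12\|v_s\|^2+\cE(v)$ and $\vartheta=\frac{3p+5}{4(p+1)}<1$. Then
\begin{equation}\label{lyap}
E'(s)=-2a\|v_s\|^2+\langle h,v_s\rangle\le-2a\vartheta\|v_s\|^2+Ce^{-2s}.
\end{equation}

\begin{proposition}[Uniform bounds]\label{propbound}
We have $\sup_s\|(v,v_s)(s)\|_\cH^2+\int_\R\|v_s\|^2ds\le C$. In particular,
\begin{equation}\label{univ}
|\chi u|\le C(\alpha\beta)^{-a/2}\quad\mbox{for }\alpha,\beta>0 .
\end{equation}
\end{proposition}

\begin{proof}
Put $J(s)=\int_{-\infty}^s\|v_s\|^2$, $M=\frac12\|v\|^2$ and $I=M+2a\int_{-\infty}^sM$. By \eqref{eqv},
\[
I''=\frac{p+3}2\|v_s\|^2+\frac{p-1}2\|v\|_1^2-(p+1)E+\langle h,v\rangle .
\]
Since $E\le C-2a\vartheta J$ and $(p+1)\vartheta>\frac{p+3}2$, we get
\begin{equation}\label{vir}
I''=M''+2aM'\ge\frac{p+3}2\big(\|v_s\|^2+2aJ\big)+cJ+c\|v\|_1^2-C_1 .
\end{equation}
Also $I'=\langle v,v_s\rangle+2a\int_{-\infty}^s\langle v,v_s\rangle$, hence $I'^2\le2I(\|v_s\|^2+2aJ)$. If $cJ\ge C_1+1$ at some time, then $I''\ge\frac{p+3}4I'^2/I+1$ at all later times. The function $I^{-(p-1)/4}$ is then positive, concave and strictly decreasing on a half-line, which is impossible. So $J\le C$.

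Consequently, $\|v(\sigma)-v(s)\|\le C$ and $|M(\sigma)-M(s)|\le C(1+\|v(s)\|)$ for $|\sigma-s|\le2$. Testing \eqref{vir} against a bump function centered at $s$, we find
\[
\|v(s)\|^2-C\le C\int_{s-1}^{s+1}\|v\|_1^2\,d\sigma\le C(1+\|v(s)\|).
\]
Thus $v$ is bounded in $H^1(\R\times(s-1,s+1))$. By the trace theorem, $v(s)$ is bounded in $H^{1/2}\subset L^{p+1}$. Together with $E(s)\le C$, this bounds $(v,v_s)(s)$ in $\cH$.
\end{proof}

Let $G=(a^2-\partial_\xi^2)^{-1}$, the convolution with $\frac1{2a}e^{-a|\xi|}$. The gradient of $\cE$ for the norm $\|\cdot\|_1$ is $\cE'(w)=w-Gf(w)$. We set
\[
r=\cE'(v),\qquad\rho(s)=\|r(s)\|_1+\|v_s(s)\| .
\]
Then $r_s=v_s-G(f'(v)v_s)$ and $(v_s)_s=-2av_s-(a^2-\partial_\xi^2)r+h$. So $(r,v_s)$ solves the linear part of \eqref{eqv}, with a source of size $C\|v_s\|+\|h\|$ in $\cH$. Solutions of this linear part are free waves multiplied by $e^{-as}$. Duhamel's formula gives, for $s\ge s'$,
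\begin{equation}\label{rho}
\rho(s)\le Ce^{-\frac a2(s-s')}\rho(s')+C\int_{s'}^se^{-\frac a2(s-\sigma)}\big(\|v_s(\sigma)\|+\|h(\sigma)\|\big)d\sigma .
\end{equation}
It follows that
\begin{equation}\label{rho2}
\int_\R\rho^2ds\le C\quad\mbox{and}\quad\rho(s)\to0\mbox{ as }s\to\infty .
\end{equation}
By \eqref{lyap}, $E(s)$ has a finite limit. When $T_0=T(x_0)$, this limit is $\bar E(x_0)$, and
\begin{equation}\label{mono}
\bar E(x_0)+c\int_s^\infty\|v_s\|^2\le E(s)+Ce^{-2s}.
\end{equation}

\subsection{Extraction of the solitons}\label{sec22}

For $w\in H^1$, let $\Omega(w)=\{\xi:|w(\xi)|\ge\eps_0\}$.

\begin{lemma}[Almost stationary functions]\label{lemPS}
(i) If $\|w\|_1\le K$, then
\[
|Gf(w)|+|\partial_\xi Gf(w)|\le C_K\big(e^{-a\dist(\xi,\Omega(w))}+\|\cE'(w)\|_1\big).
\]
(ii) Let $w_n$ be bounded in $H^1$, with $\cE'(w_n)\to0$ in $H^1$. Along a subsequence, there are $k\ge0$ solitons $Q_j$ and centers with $\zeta_{j+1,n}-\zeta_{j,n}\to\infty$, such that $w_n-\sum_jQ_j(\cdot-\zeta_{j,n})\to0$ in $H^1$. In particular, $\cE(w_n)\to\sum_j\cE(Q_j)$.
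\end{lemma}

\begin{proof}
(i) By the Sobolev inequality, $\Omega=\Omega(w)$ is covered by at most $C_K$ unit intervals. Let $\delta=\|\cE'(w)\|_1$. By \eqref{eta}, $|w|\le\eta G|w|+CG\mathbf 1_\Omega+C\delta$. Iterating this inequality gives
\[
|w|\le C(a^2-\eta-\partial_\xi^2)^{-1}\mathbf 1_\Omega+C\delta\le C\big(e^{-\mu\dist(\xi,\Omega)}+\delta\big),\qquad\mu=\sqrt{a^2-\eta}.
\]
Hence $|f(w)|\le C(e^{-p\mu\dist(\xi,\Omega)}+\delta)$. Since $p\mu>a$ for small $\eta$, one more convolution gives the claim.

(ii) Along a subsequence, group the intervals covering $\Omega(w_n)$ into clusters of bounded diameter, with mutually diverging centers $\zeta_{j,n}$. Then $w_n(\cdot+\zeta_{j,n})$ converges locally uniformly to a soliton $Q_j$. By (i), $w_n$ is uniformly small far from the centers. As $|f(w)|\le C|w|^{p}$, we get $f(w_n)-\sum_jf(Q_j)(\cdot-\zeta_{j,n})\to0$ in $L^2$. It remains to apply $G$.
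\end{proof}

By (i), every soliton satisfies $|Q|+|Q'|\le Ce^{-a|\xi|}$. Multiplying \eqref{eqQ} by $Q$ and by $Q'$, we obtain $\|Q\|_{L^\infty}>\eps_0$ and
\begin{equation}\label{EQ}
\cE(Q)=\frac{p-1}{2(p+1)}\|Q\|_1^2,\qquad\frac12|Q'|^2+\frac{a^2}2|Q|^2-F(Q)=|Q'|^2 .
\end{equation}
In particular, $E_*>0$. From now on, $T_0=T(x_0)$, $v=v_{x_0}$ and
\[
\zeta_-(s)=\min\Omega(v(s)),\qquad\zeta_+(s)=\max\Omega(v(s)).
\]

\begin{proposition}[Every blow-up point carries a soliton]\label{propdec}
$ $\\
(i) Every sequence $s_n\to\infty$ has a subsequence along which \eqref{decomp} holds, with $k\ge1$ and $\sum_j\cE(Q_j)=\bar E(x_0)$.\\
(ii) Along this subsequence, $\zeta_+(s_n)-\zeta_{k,n}$ and $\zeta_-(s_n)-\zeta_{1,n}$ converge. Moreover, $\zeta_\pm(s+\sigma)-\zeta_\pm(s)\to0$ as $s\to\infty$, uniformly for $|\sigma|\le1$.\\
(iii) We have $|T(x)-T(x')|<|x-x'|$ whenever $x\ne x'$.
\end{proposition}

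\begin{proof}
(i) By \eqref{rho2} and Lemma \ref{lemPS}, we only have to exclude $k=0$. In that case $\bar E(x_0)=0$, so $k=0$ for all sequences and $N(s)=\|v(s)\|_{L^\infty}\to0$. The fundamental solution of \eqref{eqv} is $\frac12e^{-as}\mathbf 1_{|\xi|<s}$. Hence, for any $\delta>0$, there is $s_1>0$ such that
\[
N(s)\le C_\delta(1+s)e^{-as}+\delta\int_{s_1}^s(s-\sigma)e^{-a(s-\sigma)}N(\sigma)\,d\sigma\quad\mbox{for }s\ge s_1 .
\]
This gives $N(s)\le C_\mu e^{-\mu s}$ for every $\mu<a$. With $\mu$ close to $a$, we get $|f(u)|\le C(\alpha\beta)^{-1/2}$, which is integrable in the cone. By d'Alembert's formula, $u$ is bounded there. This contradicts the continuation criterion.

(ii) Let $\xi_*=\max\Omega(Q_k)$. By \eqref{eta}, $|Q_k|^2$ is convex on $[\xi_*,\infty)$, so its derivative at $\xi_*$ is negative. If $|\sigma_n|\le1$, then $v(s_n+\sigma_n)-v(s_n)\to0$ in $L^2$, hence uniformly. Therefore $\zeta_+(s_n+\sigma_n)-\zeta_{k,n}\to\xi_*$. This proves both claims for $\zeta_+$, and the case of $\zeta_-$ is symmetric.

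(iii) Otherwise, two points of the graph lie on a null line. Take the earlier one as vertex. By symmetry, the later one is $(\alpha,\beta)=(-\alpha_0,0)$ with $\alpha_0>0$. The bound \eqref{univ} at the later point gives $|v|\le C(\alpha/\alpha_0)^{a/2}$. But $\zeta_+(s)=o(s)$ by (ii), so that $\alpha\to0$ along $\xi=\zeta_+(s)$, where $|v|=\eps_0$. This is a contradiction.
\end{proof}

By (iii), the closed backward light cone of a blow-up point lies in $D$, except for its vertex.

\section{From the solitons to the blow-up curve}\label{sec3}

Since $v$ only describes $u$ inside the light cone, we have to cross its boundary. We do this in three steps:\\
- In Section \ref{sec31}, we extend self-similar solutions up to their blow-up curve.\\
- In Section \ref{sec32}, we show that $u$ follows the extension of its outermost soliton.\\
- In Section \ref{sec33}, we deduce a bound on $\bar E(x)$ for $x$ near $x_0$.

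\medskip

We work on the right of $x_0$, where $\alpha>0$. The left side follows by reflection.

\subsection{Self-similar solutions outside the light cone}\label{sec31}

A soliton $Q$ gives the solution $u_Q=(\alpha\beta)^{-a/2}Q(\xi)$ in the cone. We write
\[
u_Q=\alpha^{-a}W(z),\qquad z=\beta/\alpha=e^{-2\xi},\qquad\psi=|W|^{-1/a}.
\]

\begin{lemma}[Concavity]\label{lemQ}
(i) There is $z_r\in(0,\infty)$ such that $W$ extends as a $C^2$ function without zeros to $(-z_r,\infty)$, and $u_Q$ solves \eqref{equ} for $\alpha>0$, $\beta>-z_r\alpha$. The function $\psi$ is concave, $\psi(z)\to0$ as $z\to-z_r$, and $\psi(z)\ge c(z+z_r)$ for some $c>0$.\\
(ii) Let $d_r=\frac{z_r-1}{z_r+1}$ be the slope of the half-line $\beta=-z_r\alpha$ in the $(x,t)$ plane, and let $d_l$ be the slope of the corresponding half-line on the left. If $Q$ is given by \eqref{scalar}, then $d_r=d_l=-\tanh\zeta$. If $Q$ is not scalar, then $\psi$ is not affine on $(0,\infty)$ and $d_r<d_l$.
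\end{lemma}

\begin{proof}
(i) The equation for $W$ is $zW''+(a+1)W'+\frac14f(W)=0$. The decay of $Q$ shows that $W$ is bounded as $z\to0^+$. Hence
\[
W'(z)=-\frac14\int_0^1\theta^af(W(\theta z))\,d\theta .
\]
For a given $W(0)$, this equation has a unique solution on both sides of $0$, by contraction, and this solution is $C^2$. So $W(0)\ne0$, and $W$ extends to a maximal interval $(-z_r,\infty)$.

The function $H=2z|W'|^2+2aW\cdot W'+F(W)$ satisfies $zH'+(a+1)H=0$, because $a(p+1)=2(a+1)$. It is bounded near $0$, so $H\equiv0$. A zero of $W$ would then be a zero of $W'$, which uniqueness excludes. Using $H=0$ to eliminate $F(W)$, we obtain
\[
z(|W|^2)''=2z|W'|^2-2(a+1)W\cdot W'-\frac{p+1}2F(W)=(p+3)z|W'|^2 .
\]
Since $1+\frac1{2a}=\frac{p+3}4$, this yields
\begin{equation}\label{conc}
\psi''=-\frac{p+3}{2a}\,|W|^{-\frac1a-4}\big(|W|^2|W'|^2-(W\cdot W')^2\big)\le0 .
\end{equation}
The decay of $Q$ at $-\infty$ gives $\psi(z)\ge cz$ for $z>0$. Thus $\psi'>0$ everywhere, and $z_r\le\psi(0)/\psi'(0)$. By maximality, $W$ is unbounded near $-z_r$, so $\psi\to0$ there. Finally, $\psi(z)/(z+z_r)$ is nonincreasing, hence at least $c$.

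(ii) The scalar case is explicit. If $\psi$ is affine on $(0,\infty)$, then $W/|W|$ is constant by \eqref{conc}, and $Q$ is scalar. Assume that $\psi$ is not affine. The function associated with $Q(-\xi)$ is $\tilde\psi(z)=z\psi(1/z)$ for $z>0$. Let $-z_l$ be its zero, so that $d_l=\frac{1-z_l}{1+z_l}$. The asymptote of $\psi$ at infinity is $\tilde\psi(0)z+\tilde\psi'(0)$. By concavity, $\tilde\psi(0)<\psi'(0)$ and $\psi(0)<\tilde\psi'(0)$. Therefore
\[
z_rz_l\le\frac{\psi(0)\tilde\psi(0)}{\psi'(0)\tilde\psi'(0)}<1,
\]
which means that $d_r<d_l$.
\end{proof}

\subsection{Extension of the solution across the light cone}\label{sec32}

\begin{lemma}[Bound beyond the last soliton]\label{lemext}
Let $Z(s)$ be a Lipschitz function with $|Z'|\le\frac12$ and $Z\ge\zeta_+$ for large $s$. Write the curve $\xi=Z(s)$ as $\beta=B(\alpha)$, where $B$ is increasing. There are $\alpha_1>0$ and $\delta\in(0,1)$ such that the region
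\[
0<\alpha\le\alpha_1,\qquad-\delta B(\alpha)\le\beta\le B(\alpha)
\]
lies in $D$, and $|u|\le C(\alpha B(\alpha))^{-a/2}$ in this region.
\end{lemma}

\begin{proof}
Put $\ell(\alpha)=(\alpha B(\alpha))^{-a/2}$ and $\theta=\frac1{2p}<\frac a2$, and take $\alpha_1$ small. For $0<\beta\le B(\alpha)$ we have $|v|\le\eps_0$, hence $|f(u)|\le\eta|u|/(\alpha\beta)$.

Given $\alpha_2>0$, let $N$ be the best constant in the inequality $|u|\le N\ell(\alpha)(B(\alpha)/\beta)^\theta$ for $\alpha_2\le\alpha\le\alpha_1$ and $0<\beta\le B(\alpha)$. It is finite by Proposition \ref{propdec} (iii). Apply \eqref{rect} with $\beta_1=B(\alpha)$. The three boundary terms are bounded by $C\ell(\alpha)$. As $B^{\theta-a/2}$ is decreasing, the last term is at most
\[
\frac{\eta N}4B(\alpha)^{\theta-\frac a2}\int_\alpha^\infty\frac{d\alpha'}{\alpha'^{1+a/2}}\int_\beta^\infty\frac{d\beta'}{\beta'^{1+\theta}}=\frac{p\eta}aN\ell(\alpha)\Big(\frac{B(\alpha)}\beta\Big)^\theta .
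\]
Since $\eta$ is small, $N\le C$ independently of $\alpha_2$. Thus $|f(u)|\le C\ell^p(B/\beta)^{1/2}$, where $\ell^p=\ell/(\alpha B)$. A second use of \eqref{rect} gives $|u|\le C\ell(\alpha)$ for $0\le\beta\le B(\alpha)$.

For $-\delta B(\alpha)\le\beta\le0$, apply \eqref{rect} with $\beta_1=0$. If $\delta$ is small, the segment $\alpha=\alpha_1$ of the region lies in $D$, and the boundary terms are bounded by $C_1\ell(\alpha)$, with $C_1$ independent of $\delta$. As long as $|u|\le2C_1\ell$ over $[\alpha,\alpha_1]$, the last term is at most $C\delta C_1^p\ell(\alpha)\le\frac12C_1\ell(\alpha)$. We conclude by decreasing $\alpha$, using continuity and the continuation criterion.
\end{proof}

\begin{proposition}[The last soliton determines the blow-up curve]\label{propflank}
Let $s_n\to\infty$ and $\zeta_n=\zeta_+(s_n)+O(1)$ be such that $v(\cdot+\zeta_n,s_n)$ converges locally uniformly to a soliton $Q$. Consider the solutions
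\[
\tilde u_n(\alpha,\beta)=e^{-as_n}u(e^{\zeta_n-s_n}\alpha,\;e^{-\zeta_n-s_n}\beta),
\]
with domains $D_n$. Every compact subset of $\{\alpha>0,\ \beta>-z_r\alpha\}$ lies in $D_n$ for large $n$, and $\tilde u_n\to u_Q$ uniformly on it. Every point with $\alpha>0$ and $\beta<-z_r\alpha$ lies outside $D_n$ for large $n$.
\end{proposition}

\begin{proof}
Since $\|v_s\|\to0$, we have $\tilde u_n\to u_Q$ locally uniformly in $\{\alpha,\beta>0\}$. Let $Z$ be the piecewise affine function equal to $\zeta_++1$ at large integers. By Proposition \ref{propdec} (ii), $Z'\to0$ and Lemma \ref{lemext} applies. After rescaling, it gives
\begin{equation}\label{bn}
|\tilde u_n|\le C(\alpha B_n(\alpha))^{-a/2}\quad\mbox{for }0<\alpha\le\alpha_{1,n},\ -\delta B_n(\alpha)\le\beta\le B_n(\alpha).
\end{equation}
Here $\alpha_{1,n}\to\infty$ and $B_n$ is increasing. There is $c>0$ such that $B_n(\alpha)\ge c\alpha$ on any given compact subset of $(0,\infty)$, for $n$ large.

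Take $\delta'>0$ small and $|\beta|\le\delta'\alpha$. By \eqref{rect},
\[
\tilde u_n(\alpha,\beta)=\tilde u_n(\alpha,\delta'\alpha)+\frac14\int_\alpha^{\alpha_{1,n}}\!\!\int_\beta^{\delta'\alpha}f(\tilde u_n)+O(e^{-as_n}).
\]
The same identity holds for $u_Q$, with $\alpha_{1,n}$ replaced by $\infty$ and no error. By \eqref{bn}, the part $\alpha'\ge A$ of the integral is small for large $A$, uniformly in $n$. Let $M(\alpha)=\limsup_n\sup_{|\beta|\le\delta'\alpha}|\tilde u_n-u_Q|$. Then $M(\alpha)\le C\alpha^{-a}$, and Fatou's lemma gives
\[
M(\alpha)\le C\delta'\alpha\int_\alpha^\infty\alpha'^{-2}M(\alpha')\,d\alpha' .
\]
Hence $M=0$ if $\delta'$ is small. The identity then shows that the convergence is locally uniform in the sector $|\beta|\le\delta'\alpha$.

Now let $-z_r\alpha<\beta<0$. The function $u_Q$ is bounded on the rectangle $[\alpha,A]\times[\beta,0]$. For large $A$, we already have uniform convergence on its two past sides. By \eqref{rect}, Gronwall's inequality and the continuation criterion, the rectangle lies in $D_n$ for large $n$, and $\tilde u_n\to u_Q$ uniformly on it.

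Finally, suppose that a point with $\beta<-z_r\alpha$ lies in $D_n$ for infinitely many $n$. Apply \eqref{univ} with this point as vertex; this bound is invariant under our rescaling. It shows that $u_Q$ is bounded near some point of the half-line $\beta=-z_r\alpha$, which contradicts Lemma \ref{lemQ}.
\end{proof}

For large $s$, let $x_-(s)<x_0<x_+(s)$ be the solutions of $(x-x_0)^2-(T(x)-T_0)^2=e^{-2s}$. They are unique by Proposition \ref{propdec} (iii), and they cover a punctured neighborhood of $x_0$. We put
\[
d_\pm(s)=\frac{T(x_\pm(s))-T_0}{x_\pm(s)-x_0}.
\]

\begin{corollary}[Slopes of the blow-up curve]\label{corslope}
We have $\artanh d_\pm(s)=-\zeta_\pm(s)+O(1)$ as $s\to\infty$. If $v(s)\to Q$ in $H^1$, then $T'_r(x_0)=d_r$ and $T'_l(x_0)=d_l$.
\end{corollary}

\begin{proof}
In the rescaled variables, the point of the graph above $x_+(s_n)$ satisfies $\alpha\beta=-1$. By Proposition \ref{propflank}, it converges to $(z_r^{-1/2},-z_r^{1/2})$. This means that $\artanh d_+(s_n)+\zeta_n\to\artanh d_r$. Every sequence $s_n\to\infty$ has a subsequence to which this applies. If $v(s)\to Q$, we may take $\zeta_n=0$.
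\end{proof}

\subsection{The energy of neighboring points}\label{sec33}

\begin{proposition}[Energy drop]\label{propdrop}
Let $x_n\to x_0$ with $x_n\ne x_0$. There are a soliton $Q$, occurring in a decomposition \eqref{decomp} at $x_0$, and a scalar soliton $\tilde Q$ such that, along a subsequence,
\[
\limsup_n\bar E(x_n)\le\cE(\tilde Q)\le\cE(Q).
\]
\end{proposition}

\begin{proof}
We may assume that $x_n=x_+(s_n)$, and that \eqref{decomp} holds along $s_n$. Let $Q=Q_k$ and $\zeta_n=\zeta_{k,n}$. After shifting $\zeta_n$ by a constant, we have $z_r=1$. In the variables of Proposition \ref{propflank}, the point $(x_n,T(x_n))$ becomes a point $Y_n$, and $Y_n\to(1,-1)$. Set
\[
w_n(\xi,\sigma)=v_{x_n}(\xi+\zeta_n,\sigma+s_n).
\]
Up to the cut-off, $w_n=e^{-a\sigma}\tilde u_n(\alpha,\beta)$ with $(\alpha,\beta)=Y_n+e^{-\sigma}(e^\xi,e^{-\xi})$. Hence $w_n$ converges locally uniformly to
\[
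w(\xi,\sigma)=e^{-a\sigma}u_Q(1+e^{\xi-\sigma},-1+e^{-\xi-\sigma}).
\]
Here $\alpha+\beta=2e^{-\sigma}\cosh\xi$, so that
\begin{equation}\label{modw}
|w|=\Big(2\cosh\xi\;\frac{\psi(z)}{1+z}\Big)^{-a}\le C\cosh^{-a}\xi,\qquad z=\frac\beta\alpha .
\end{equation}

We next control $w_n$ for large $|\xi|$. Where $\beta\ge1$, we have $|\tilde u_n|\le C$ by \eqref{univ} at the vertex $x_0$. Where $\beta\le1$ and $A\le\alpha\le\alpha_{1,n}$, with $A$ a large constant, the same bound follows from \eqref{bn}. Where $\alpha\ge\alpha_{1,n}$, the original point stays in a fixed compact subset of $D$, and $\tilde u_n=O(e^{-as_n})$. In all three regions, $|w_n|\le Ce^{-a\sigma}$. For bounded $\sigma$, the remaining values of $\xi$ form a bounded set.

By \eqref{rho2} at the vertex $x_n$, each interval $[j,2j]$ contains a value of $\sigma$ at which $\rho(s_n+\sigma)^2\le C/j$. A diagonal argument gives $\sigma_n\to\infty$ such that this quantity tends to $0$, $w_n(\sigma_n)-w(\sigma_n)\to0$ locally uniformly, and
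\[
|w_n(\xi,\sigma_n)|\le C\cosh^{-a}\xi+o(1)\quad\mbox{uniformly on }\R .
\]
By Lemma \ref{lemPS}, a subsequence of $w_n(\sigma_n)$ converges in $H^1$ to some $\tilde Q$, which is a soliton or zero. By \eqref{mono}, $\limsup\bar E(x_n)\le\cE(\tilde Q)$. Since $\bar E(x_n)\ge E_*$, we have $\tilde Q\ne0$.

Letting $\sigma\to\infty$ in \eqref{modw}, we find $|\tilde Q|=(2\psi'(-1)\cosh\xi)^{-a}$. The function $\psi$ associated with $\tilde Q$ is therefore affine, and $\tilde Q$ is scalar by Lemma \ref{lemQ} (ii). By concavity, $\psi(z)\le\psi'(-1)(1+z)$, which reads $|Q|\ge|\tilde Q|$. Since $(a^2-\partial_\xi^2)\cosh^{-a}\xi>0$, we get
\[
\|\tilde Q\|_1^2=\int|\tilde Q|\,(a^2-\partial_\xi^2)|\tilde Q|\le\int|Q|\,(a^2-\partial_\xi^2)|\tilde Q|\le\|Q\|_1\|\tilde Q\|_1 .
\]
Thus $\cE(\tilde Q)\le\cE(Q)$ by \eqref{EQ}.
\end{proof}

\section{Motion of the solitons}\label{sec4}

This section has three parts:\\
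- In Section \ref{sec41}, we prove convergence when there is only one soliton.\\
- In Section \ref{sec42}, we bound $\zeta_\pm(s)$ by a comparison principle.\\
- In Section \ref{sec43}, we show that solitons cannot escape on one side only.

\subsection{The case of one soliton}\label{sec41}

\begin{proposition}[Convergence]\label{propconv}
If \eqref{decomp} holds with $k=1$ along some sequence, then $(v,v_s)(s)\to(Q,0)$ in $\cH$ for some soliton $Q$.
\end{proposition}

\begin{proof}
We have $\cE(Q_1)=\bar E(x_0)$. Let $\tilde\rho=\rho+e^{-s}$ and $y(s)=\int_s^\infty\tilde\rho^2$. By \eqref{rho} and \eqref{mono}, $y\le C\tilde\rho^2+C|E-\bar E(x_0)|$. Take $\theta$ and $\delta$ from Lemma \ref{lemLS}, applied to $Q_1$. As long as $\|v(s)-Q_1(\cdot-\zeta_{1,n})\|_1<\delta$, we obtain $y^{1-\theta}\le C\tilde\rho$, that is,
\[
\tilde\rho\le-C(y^\theta)' .
\]
On such an interval starting at $s_n$, we thus have $\int\|v_s\|\,ds\le Cy(s_n)^\theta$. Moreover, $v=Gf(v)+r$ gives
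\[
\|v(s)-v(s')\|_1\le C\|v(s)-v(s')\|+\rho(s)+\rho(s').
\]
For large $n$, these two bounds show that $v$ never leaves the $\delta$-neighborhood, and that it converges in $H^1$. The limit is a soliton by Proposition \ref{propdec}.
\end{proof}

\subsection{A comparison principle for the integrated energy}\label{sec42}

Introduce the energy density and the discrepancy
\[
\mathsf e=\frac12\big(|v_s|^2+|v_\xi|^2+a^2|v|^2\big)-F(v),\qquad\Delta=\frac12\big(|v_s|^2+|v_\xi|^2-a^2|v|^2\big)+F(v).
\]
From \eqref{eqv},
\[
\partial_s\mathsf e=\partial_\xi(v_s\cdot v_\xi)-2a|v_s|^2+h\cdot v_s,\qquad(\partial_s+2a)(v_s\cdot v_\xi)=\partial_\xi\Delta+h\cdot v_\xi .
\]
Hence, for any smooth function $\varphi(\xi)$,
\begin{equation}\label{local}
\frac d{ds}\int\Big(\varphi\,\mathsf e-\frac{\varphi'}{2a}v_s\cdot v_\xi\Big)=-2a\int\varphi|v_s|^2+\frac1{2a}\int\varphi''\Delta+\int h\cdot\Big(\varphi v_s-\frac{\varphi'}{2a}v_\xi\Big).
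\end{equation}
By \eqref{eta}, $\mathsf e\ge0$ outside $\Omega(v(s))$. By \eqref{EQ}, along any sequence satisfying \eqref{decomp},
\begin{equation}\label{dens}
\mathsf e(s_n)-\sum_j|Q_j'|^2(\cdot-\zeta_{j,n})\to0\mbox{ in }L^1,\qquad\int|Q_j'|^2\ge E_* .
\end{equation}

\begin{proposition}[Logarithmic confinement]\label{proplog}
We have
\[
\limsup_{s\to\infty}\frac{\pm a\,\zeta_\pm(s)}{\log s}\le\frac12\Big(\frac{\bar E(x_0)}{E_*}-1\Big).
\]
\end{proposition}

\begin{proof}
We treat $\zeta_+$. Let $\varphi$ be smooth and convex, with $\varphi(\xi)=\max(\xi,0)$ for $|\xi|\ge1$, and set
\[
\Phi(R,s)=\int\Big(\varphi(\xi-R)\,\mathsf e-\frac1{2a}\varphi'(\xi-R)\,v_s\cdot v_\xi\Big)d\xi .
\]
By \eqref{local}, \eqref{h} and Lemma \ref{lemPS} (i), for large $s$ and $|R|\le2s$,
\begin{equation}\label{dPhi}
\partial_s\Phi(R,s)\le C\big(e^{-2a\dist(R,\Omega(v(s)))}+\rho(s)^2+se^{-s}\big).
\end{equation}

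\textbf{Step 1.} (The barrier.) Fix $\eps\in(0,\frac14)$ and put
\[
\mu=(1-2\eps)E_*,\qquad E_1=\bar E(x_0)+\eps,\qquad\lambda=\frac{\log s}a,\qquad L=\frac{\lambda E_1}{2\mu}.
\]
Define $\Psi(R,s)=\frac\mu{2\lambda}(L-R)_+^2$ for $R\ge-L$, and $\Psi(R,s)=-E_1R$ for $R\le-L$. This function is $C^1$, with $0\le\partial_R^2\Psi\le\mu/\lambda$ and $\partial_s\Psi\ge0$.

For large $s$, the function $\Phi-\Psi$ vanishes for $R\ge s+C$, and has slope $E_1-E(s)>0$ for $R\le-s-C$. So its maximum $N(s)$ over $R\in\R$ is attained at some $R(s)$ with $|R(s)|\le2s$.

\medskip

\textbf{Step 2.} (The maximum is far from the solitons.) We claim that, for large $s$,
\[
\dist(R(s),\Omega(v(s)))\ge\frac{1+\eps}2\lambda .
\]
Otherwise, there is a sequence $s_n$ satisfying \eqref{decomp} and an index $j$ such that $(\zeta_{j,n}-R_n)/\lambda_n\to y_0$, where $R_n=R(s_n)$, $\lambda_n=\lambda(s_n)$ and $|y_0|\le\frac{1+\eps}2$. Consider
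\[
\Theta_n(y)=\frac{\Phi(R_n+\lambda_ny,s_n)-\Phi(R_n,s_n)}{\lambda_n}-y\,\partial_R\Phi(R_n,s_n).
\]
Since $R_n$ is a maximum point, $\Theta_n(y)\le\mu y^2/2$. By \eqref{dens} and $\|v_s\|\to0$, a subsequence of $\Theta_n$ converges locally uniformly to a convex, piecewise affine function $\Theta$, whose slope jumps by at least $E_*$ at $y_0$. As $\Theta(0)=0$ and $\Theta\le\mu y^2/2$, the function $\Theta$ is differentiable at $0$, with $\Theta'(0)=0$. Hence $y_0\ne0$, and
\[
\frac\mu2\ge\Theta\Big(\frac{y_0}{|y_0|}\Big)\ge E_*(1-|y_0|)\ge\frac{1-\eps}2E_* .
\]
This contradicts the choice of $\mu$.

\medskip

\textbf{Step 3.} (Conclusion.) The function $N$ is locally Lipschitz, and $N'(s)=\partial_s(\Phi-\Psi)(R(s),s)$ for almost every $s$. By \eqref{dPhi} and Step 2, $N'\le C(s^{-1-\eps}+\rho^2)$. So $N$ is bounded above, by \eqref{rho2}. At $R=L-\lambda$, this gives $\Phi(R,s)\le\frac12\mu\lambda+C$.

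Consider a sequence of times along which $\zeta_+-R\to\infty$. Since $\mathsf e\ge0$ for $\xi\ge\zeta_+$, we may replace the weight $\varphi(\xi-R)$ by its minimum with $\zeta_+-R$ to get a lower bound for $\Phi$. Then \eqref{dens} yields $\Phi(R,s)\ge(E_*-o(1))(\zeta_+-R)$. Altogether, $\zeta_+\le L-\frac\lambda2+o(\lambda)$. Letting $\eps\to0$ ends the proof.
\end{proof}

\subsection{Escape on both sides}\label{sec43}

\begin{proposition}[No one-sided escape]\label{propboth}
If $\zeta_+$ is bounded above, then $\zeta_-$ is bounded below, and conversely.
\end{proposition}

\begin{proof}
Assume that $\zeta_+\le C$, and let $\omega(\xi)=1+\xi_+$. We have $\omega(\xi)\le(1+|\xi-\xi'|)\omega(\xi')$. By d'Alembert's formula, the linear flow of \eqref{eqv} therefore has norm at most $C(p)e^{-as/2}$ in the space $\cH$ with weight $\omega$. By \eqref{eta},
\[
\|\omega f(v)\|\le\eta\|\omega v\|+C,\qquad\|\omega f'(v)v_s\|\le\eta\|\omega v_s\|+C\|v_s\|,
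\]
and $\|\omega h\|\le Ce^{-as}$. All these norms are finite, as $v(s)$ has compact support. Since $\eta$ is small, Duhamel's formula for $v$ gives $\sup_s\int\omega^2|\mathsf e|\,d\xi<\infty$. We then differentiate this formula in $s$, placing the derivative on $f(v)$ in the nonlinear term. Young's inequality gives $\int\|\omega v_s\|^2ds<\infty$.

Now use \eqref{local} with $\varphi=\xi$. It shows that $\int\xi\,\mathsf e\,d\xi$ is bounded below, hence $\int\xi_-\mathsf e\,d\xi\le C$. If $\zeta_-(s_n)\to-\infty$, the last integral is at least $(E_*-o(1))|\zeta_-(s_n)|$, as in Step 3 above. This is a contradiction. The converse follows by reflection.
\end{proof}

\section{Conclusion of the proofs}\label{sec5}

\begin{proof}[Proof of Theorem \ref{th1} and of item (i) in Theorem \ref{th3}]
Suppose that $k=1$ along some sequence. Then $v$ converges to a soliton by Proposition \ref{propconv}. Corollary \ref{corslope} and Lemma \ref{lemQ} give case (i) or case (ii).

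Otherwise, $k\ge2$ along every sequence, so $\zeta_+-\zeta_-\to\infty$. By Proposition \ref{propboth}, $\limsup\zeta_+=+\infty$ and $\liminf\zeta_-=-\infty$. Corollary \ref{corslope} then gives case (iii).

Let $x_0\in\cS$. Since $k\ge2$, Proposition \ref{propdrop} gives
\[
\limsup_{x\to x_0,\ x\ne x_0}\bar E(x)\le\bar E(x_0)-E_* .
\]
Hence each of the sets $\{x\in\cS:jE_*\le\bar E(x)<(j+1)E_*\}$ is discrete. As $\bar E$ is locally bounded by Proposition \ref{propbound}, item (i) of Theorem \ref{th3} follows. Finally, a function has at most countably many points where its one-sided derivatives exist and differ. So there are at most countably many spacelike corners.
\end{proof}

\begin{proof}[Proof of item (ii) in Theorem \ref{th3}]
Suppose that $x_n\in\cS$, $x_n\to x_0$ and $x_n\ne x_0$. Then $\bar E(x_n)\ge2E_*$. Proposition \ref{propdrop} provides a scalar soliton of energy at least $2E_*$, contrary to the assumption.
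\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $Z(s)=\frac\nu a\log s$. If $x_0\in\cR$ and $\nu=0$, let $Z$ be a large constant instead. By Proposition \ref{proplog} or Theorem \ref{th1}, $|\zeta_\pm|\le Z$ for large $s$. Where $|\xi|\le Z(s)$, we have $s\sim|\log(T_0-t)|$ and
\[
|u|\le Ce^{as}=C(T_0-t)^{-a}\cosh^a\xi\le C(T_0-t)^{-a}s^\nu .
\]
Where $\xi\ge Z(s)$, the quantities $\alpha$ and $T_0-t$ are comparable, and $B(\alpha)$ is comparable to $\alpha|\log\alpha|^{-(p-1)\nu}$. Lemma \ref{lemext} gives the bound on $u$ there. It also shows that $-\beta\ge\delta B(\alpha)$ on the right half of the blow-up curve, which is the bound on $T$. The left side is symmetric.
\end{proof}

\section{Accumulation of characteristic points}\label{sec6}

In this section, we prove item (iii) of Theorem \ref{th3}. Here $F$ is given by \eqref{Fex}, $p=3$ and $a=1$. Put $q_0=\sqrt2/\cosh\xi$ and $E_0=\frac14\|q_0\|_1^2$. Up to translation, the scalar solitons are:\\
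- the \emph{axial} ones, $(\pm q_0,0)$ and $(0,\pm q_0)$, with energy $E_0$;\\
- the \emph{diagonal} ones, $(1-\gamma)^{-1/2}(\pm q_0,\pm q_0)$, with energy $E_d=2E_0/(1-\gamma)$.

\medskip

We first show that there are no other solitons of low energy. We then perturb a diagonal solution, so that it splits into two axial solitons at a sequence of points.

\subsection{Solitons of low energy}

\begin{lemma}[No other solitons]\label{lemlow}
For small $\gamma>0$, every soliton with energy at most $\frac52E_0$ is axial or diagonal.
\end{lemma}

\begin{proof}
Consider a sequence $\gamma\to0$ and such solitons $(q_1,q_2)$, with $q_1\not\equiv0$ and $q_2\not\equiv0$. Since $\|q_i\|_1^2\le\int q_i^4$, neither component tends to zero. Apply Lemma \ref{lemPS} to each component, for the scalar cubic equation. By the energy bound, along a subsequence and up to signs, $q_i=q_0(\cdot-\zeta_i)+o(1)$ in $H^1$.

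The function $q_1$ is in the kernel of $-\partial_\xi^2+1-q_1^2+\gamma q_2^2$. Up to translation, this is a small perturbation of $-\partial_\xi^2+1-q_0^2$, whose lowest eigenvalue $0$ is simple and isolated. Hence $q_1$ is a ground state, and $q_1>0$. Likewise, $q_2>0$.

Suppose that $q_1\not\equiv q_2$. The difference $q_1-q_2$ is in the kernel of $-\partial_\xi^2+1-V(q_1,q_2)$, where
\begin{equation}\label{V}
V(z_1,z_2)=z_1^2+z_2^2+(1+\gamma)z_1z_2\ge0 .
\end{equation}
The third min-max value of this operator is positive for small $\gamma$. If $|\zeta_1-\zeta_2|\to\infty$, this follows by localizing near each center. If $\zeta_1-\zeta_2\to\zeta$, the limit operator has the zero mode $q_0(\cdot-\zeta)-q_0$, or $q_0'$ when $\zeta=0$. This mode has exactly one zero, so $0$ is the second eigenvalue of the limit operator.

By Sturm's theorem, $q_1-q_2$ has at most one zero. The Wronskian $\mathcal W=q_1'q_2-q_1q_2'$ vanishes at $\pm\infty$, and
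\[
\mathcal W'=-(1+\gamma)q_1q_2(q_1^2-q_2^2).
\]
So $\mathcal W$ has a strict sign. But multiplying the two equations by $q_1'$ and $q_2'$ gives $\int q_1q_1'q_2^2=\int q_2q_2'q_1^2=0$. Hence $\int q_1q_2\mathcal W=0$, a contradiction. Thus $q_1=q_2$, and the soliton is diagonal.
\end{proof}

\subsection{Construction of the solution}

Fix $\gamma>0$ small, so that $2E_0<E_d<\frac52E_0$. Let $\kappa=\sqrt{2/(1-\gamma)}\,(1,1)$, so that $\bar u=\kappa/(1-t)$ is a solution. For a smooth bounded function $\phi$, let $u[\phi]$ be the solution with data
\[
u(0)=\kappa,\qquad\partial_tu(0)=\kappa+(\phi,0).
\]
Define $b\in(2,3)$ by $b(b+1)=V(\kappa)=\frac{2(3+\gamma)}{1-\gamma}$, and set
\[
\Lambda_\phi(x)=\int\big(1-(y-x)^2\big)_+^b\,\phi(y)\,dy .
\]
As $\|\phi\|_{L^\infty}\to0$, the blow-up curve of $u[\phi]$ tends to $1$ uniformly. The lower bound follows from continuous dependence, and the upper bound from \eqref{univ}.

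\begin{lemma}[Creation of a characteristic point]\label{lemcreate}
Let $\phi\in C_c^\infty$. Let $J=[x',x'']$ be an interval on which $\Lambda_\phi'\ne0$, with $\Lambda_\phi(x')\Lambda_\phi(x'')<0$. If $\delta>0$ and $\|\tilde\phi-\phi\|_{L^\infty}$ are small enough, then $u[\delta\tilde\phi]$ has a characteristic point in $J$.
\end{lemma}

\begin{proof}
Suppose that $\delta_n\to0$, $\phi_n\to\phi$ uniformly, and that $u[\delta_n\phi_n]$ has no characteristic point in $J$. By \eqref{mono} and continuous dependence at a fixed large $s$, we have $\bar E\le E_d+o(1)$ on $J$. By Theorem \ref{th1} and Lemma \ref{lemlow}, the profile at each point of $J$ is axial or diagonal.

Let $g_n$ be the difference of the two components of $u[\delta_n\phi_n]$, divided by $\delta_n$. It solves $\partial_t^2g_n=\partial_x^2g_n+V(u)g_n$. For each $t_1<1$, it converges in $C^1$ on $\{t\le t_1\}$ to the solution of
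\begin{equation}\label{lin}
\partial_t^2g=\partial_x^2g+\frac{b(b+1)}{(1-t)^2}g,\qquad g(0)=0,\quad\partial_tg(0)=\phi .
\end{equation}
For any $\bar x$, the function $\Pi=(1-t)^{-b}\big((1-t)^2-(x-\bar x)^2\big)_+^b$ solves the same equation. Hence
\begin{equation}\label{pair}
\int(\Pi\,\partial_tg-g\,\partial_t\Pi)\,dx=\Lambda_\phi(\bar x)\quad\mbox{for all }t<1 .
\end{equation}

\textbf{Step 1.} (There is no diagonal profile in $J$.) Suppose that the profile at $x_n\to\bar x$ is diagonal, and let $v_n$ be the corresponding function \eqref{defv}. Then $\bar E(x_n)=E_d$. By \eqref{mono} and \eqref{rho}, both $\rho(s)$ and $E(s)-E_d$ are arbitrarily small for all $s\ge S$, if we take first $S$ and then $n$ large. Since $E_d$ is not a multiple of $E_0$, Lemmas \ref{lemPS} and \ref{lemlow} show that $v_n(s)$ stays close to a single diagonal soliton. By continuity, this soliton is $\kappa/\cosh(\xi-\zeta_n(s))$. We may take $\zeta_n(S)=0$, and $\zeta_n$ varies little on time intervals of fixed length.

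The function $w_n=e^{-s}\chi g_n$ satisfies
\[
(\partial_s+1)^2w_n-\partial_\xi^2w_n=V(v_n)w_n+h_n,\qquad\|h_n(s)\|\le Ce^{-2s},
\]
with $C$ independent of $n$. The operator $-\partial_\xi^2-b(b+1)\cosh^{-2}\xi$ has the eigenvalues $-b^2$, $-(b-1)^2$, $-(b-2)^2$, and the rest of its spectrum is $[0,\infty)$. So the flow with this fixed potential has a two-dimensional unstable space, with rates $b-1$ and $b-2$, and decays exponentially on an invariant complement. The coordinate associated with the rate $b-2$ is
\[
A(w)=\int(\partial_sw+bw)\sinh\xi\,\cosh^{-b}\xi\,d\xi .
\]
Let $w=e^{-s}\chi g$, with vertex $(\bar x,1)$. At each fixed $s$, $(w_n,\partial_sw_n)\to(w,\partial_sw)$ in $\cH$. In the variables $(\xi,s)$, we have $\partial_{\bar x}\Pi=2be^{-(b-1)s}\sinh\xi\cosh^{-b}\xi$. Differentiate \eqref{pair} in $\bar x$, and evaluate this conserved flux on the hyperbolas of constant $s$. We get
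\[
2be^{-(b-2)s}A(w)\to\Lambda_\phi'(\bar x)\ne0\quad\mbox{as }s\to\infty .
\]
So the unstable part of $w$ tends to infinity. Its stable part is bounded, by Duhamel's formula.

Fix $\tau$ such that the flow over a time $\tau$ at least doubles the norm on the unstable space, and at least halves it on the complement. Let $a_j^+$ and $a_j^-$ be the norms of the unstable and stable parts of $(w_n,\partial_sw_n)(S+j\tau)$, for the potential centered at $\zeta_n(S+j\tau)$. The projections depend continuously on the center, in operator norm. Taking $S$ and then $n$ large, we obtain $a_0^+\ge a_0^-+1$ and
\[
a^+_{j+1}\ge2a_j^+-\tfrac18(a_j^++a_j^-+1),\qquad a^-_{j+1}\le\tfrac12a_j^-+\tfrac18(a_j^++a_j^-+1).
\]
By induction, $a_j^+\ge a_j^-+1$ and $a^+_{j+1}\ge\frac74a_j^+$ for all $j$. This contradicts the boundedness of $v_n$.

\medskip

\textbf{Step 2.} (The axial direction is constant on $J$.) Fix a large $n$. By Step 1, $\bar E\equiv E_0$ on $J$. By \eqref{lyap} and Dini's theorem, $E(s)\to E_0$ uniformly for vertices above $J$. By \eqref{mono} and \eqref{rho}, $\rho(s)\to0$ uniformly as well. So, for $S$ large, $v_x(s)$ is close to an axial soliton for all $(x,s)\in J\times[S,\infty)$. This set is connected, so the direction of the soliton does not depend on $(x,s)$.

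\medskip

\textbf{Step 3.} (The directions at the endpoints differ.) The function $Y=(1-t)^bg$ solves the damped equation $\partial_t^2Y+\frac{2b}{1-t}\partial_tY=\partial_x^2Y$. By the energy inequality for $Y$ and $\partial_xY$, the derivative $\partial_tY$ is bounded. Thus $Y$ converges uniformly as $t\to1$. Passing to the limit in \eqref{pair}, we see that $Y(\cdot,1)$ is a positive multiple of $\Lambda_\phi$.

Take $t_1$ close to $1$, then $n$ large. At time $t_1$, both $g_n$ and $\partial_tg_n$ have the sign of $\Lambda_\phi(x')$ on the section of the backward light cone of the blow-up point above $x'$. Since $V\ge0$, d'Alembert's formula shows that $g_n$ keeps this sign up to the vertex. The same holds at $x''$, with the opposite sign. So the axial profiles at $x'$ and $x''$ have different directions. This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of item (iii) in Theorem \ref{th3}]
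For $n\ge1$, let $r_n=4^{-n}$. Choose $\phi_n\in C_c^\infty(1+r_n,1+2r_n)$ such that $\Lambda_{\phi_n}(3r_n)=0\ne\Lambda'_{\phi_n}(3r_n)$. This is possible, since these two linear forms in $\phi_n$ are independent. Lemma \ref{lemcreate} applies to $\phi_n$ on some interval $J_n\subset(2r_n,\frac72r_n)$.

Choose $\delta_n>0$ decreasing fast enough. Then $\phi=\sum_j\delta_j\phi_j$ is smooth, and for each $n$, the solution $u[\sum_{j\ge n}\delta_j\phi_j]$ has a characteristic point in $J_n$ and satisfies $T\le1+r_n/4$. The terms with $j<n$ are supported in $\{x>1+4r_n\}$. By the finite speed of propagation, they do not change the blow-up curve near $J_n$. So $u[\phi]$ has a characteristic point in every $J_n$, and these points tend to $0$.

On the other hand, $\phi=0$ on $[-1,1]$. Hence $u[\phi]=\bar u$ in the backward light cone of $(0,1)$, and $T(0)=1$. By Theorem \ref{th1}, the origin is a scalar point, so it is non-characteristic.
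\end{proof}

\appendix

\section{A \L ojasiewicz-Simon inequality near a soliton}

This is the only place where the analyticity of $F$ is used. The functional $\cE$ need not be analytic on $H^1$, because $F$ need not be analytic at the origin. We therefore carry out the reduction of Simon \cite{S} in a weighted space.

\begin{lemma}[Gradient inequality]\label{lemLS}
For every soliton $Q$, there are $\theta\in(0,\frac12]$ and $\delta,C>0$ such that
\[
|\cE(w)-\cE(Q)|^{1-\theta}\le C\|\cE'(w)\|_1\quad\mbox{whenever }\|w-Q\|_1<\delta .
\]
\end{lemma}

\begin{proof}
The functional $\cE$ is $C^2$ on $H^1$, and $\cE''(Q)=\mathrm{Id}-Gf'(Q)$ is a self-adjoint compact perturbation of the identity. Take functions $\chi_i\in C_c^\infty$ close in $H^1$ to an orthonormal basis of its kernel. Then
\[
\mathcal N(w)=\cE'(w)+\sum_i\langle w-Q,\chi_i\rangle_1\chi_i
\]
is a $C^1$ diffeomorphism near $Q$ in $H^1$. For small $y=(y_i)$, set $w_y=\mathcal N^{-1}(\sum_iy_i\chi_i)$ and $\Gamma(y)=\cE(w_y)$.

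We claim that $\Gamma$ is analytic. Let $X$ be the space of continuous functions $w$ such that $e^{a|\xi|}w$ is bounded. By Lemma \ref{lemQ}, $e^{a|\xi|}Q(\xi)$ stays in a compact subset of $\R^m\setminus\{0\}$. Since $f(w)=e^{-pa|\xi|}f(e^{a|\xi|}w)$, the map $w\mapsto f(w)$ is analytic from a neighborhood of $Q$ in $X$ to $e^{-pa|\xi|}L^\infty$. As $p>1$, the operator $G$ maps the latter space compactly into $X$ and continuously into $H^1$. Thus $\mathcal N$ is analytic near $Q$ in $X$. Its differential at $Q$ is a compact perturbation of the identity, and its kernel lies in $H^1$, hence is trivial. By the inverse function theorem, $w_y$ is analytic in $y$ with values in $X$. The equation shows that it is also analytic with values in $H^1$, and the claim follows.

Given $w$ close to $Q$, take $y_i=\langle w-Q,\chi_i\rangle_1$. Then $\mathcal N(w)-\mathcal N(w_y)=\cE'(w)$, so $\|w-w_y\|_1\le C\|\cE'(w)\|_1$. Consequently,
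\[
|\nabla\Gamma(y)|\le C\|\cE'(w_y)\|_1\le C\|\cE'(w)\|_1,\qquad|\cE(w)-\Gamma(y)|\le C\|\cE'(w)\|_1^2 .
\]
By the inequality of \L ojasiewicz \cite{Lo} for analytic functions of finitely many variables, there is $\theta\in(0,\frac12]$ such that $|\Gamma(y)-\Gamma(0)|^{1-\theta}\le C|\nabla\Gamma(y)|$ near $0$. The lemma follows.
\end{proof}

\end{document}
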